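# Homotopy types of symmetric varieties in infinite affine space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homotopy types of $\operatorname{Sym}(\infty)$-invariant real and complex varieties in infinite affine space. For each such variety there are finite simplicial complexes $B$ and $K$ such that its truncations $X_N$ are homotopy equivalent, for all $N$ at once, to a symmetric sequence of subcomplexes of $B\times K^N$. Every such sequence occurs. We deduce that the integral homology of an irreducible complex symmetric variety is, in each degree, a finitely generated $\mathrm{FS}^{\mathrm{op}}$-module. For reducible varieties the first homology can encode any Diophantine equation, and representation stability is undecidable.

## 1. Introduction

A $\operatorname{Sym}(\infty)$-invariant closed subset of $\mathbb A^n_\infty=\operatorname{Spec}\mathbb C[x_{ij}: i\in\mathbb N,\ j\in[n]]$ is cut out by finitely many orbits of equations [Co, AH, HS]. It determines a sequence of ordinary varieties $X_N\subset(\mathbb C^n)^N$, its truncations, and much is known about their algebraic structure. Nagpal and Snowden [NS] classified the invariant closed subsets for $n=1$. Kummer and Riener [KR] described the irreducible ones, and all orbit closures, for every $n$. The dimension of $X_N$ is eventually linear in $N$ [NR1], and Draisma, Eggermont and Farooq [DEF] proved that the number of orbits of irreducible components is eventually a quasi-polynomial. Kummer and Riener also began to carry the foundations of semi-algebraic geometry over to this setting. They found that an equivariant Tarski–Seidenberg theorem holds for $n=1$ and that quantifier elimination fails for $n>1$.

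We treat two other foundational results, triangulation and finiteness of topological types. For symmetric varieties both hold up to homotopy, for every $n$. Our main result is Theorem 3.8. It attaches to every real or complex symmetric variety two finite simplicial complexes $B$ and $K$, and subcomplexes $P_N\subset B\times K^N$, such that $X_N\simeq P_N$ for all $N$, compatibly with permuting and forgetting points. Conversely, every such sequence $P_N$ comes from a complex symmetric variety. Equations of bounded size yield only finitely many sequences of homotopy types (Corollary 3.9), and the Euler characteristic $\chi(X_N)$ is always eventually an exponential polynomial (Corollary 3.10).

The individual homology groups behave very differently in the irreducible and the reducible case. If $X$ is irreducible, then $N\mapsto H_q(X_N;\mathbb Z)$ is a finitely generated module over the opposite of the category of finite sets and surjections (Theorem 4.2). Hence each Betti number is eventually of the form $\sum_j p_j(N)j^N$, and the torsion in each degree has bounded exponent. In contrast, for every $p\in\mathbb Z[t_1,\dots,t_r]$ we construct in Theorem 4.6 a symmetric variety with
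$$H_1(X_N;\mathbb Z)\cong\bigoplus_{w\in\{0,\dots,r\}^N}\mathbb Z/p(|w|_1,\dots,|w|_r),$$
where $|w|_a$ counts the occurrences of the letter $a$ in $w$. So the regularity found in [DEF] for components does not extend to the first Betti number, and no algorithm recognizes the symmetric varieties with stable homology (Corollary 4.8). Finally, Theorem 5.2 proves finite generation for a class of real projections for which quantifier elimination fails.

Earlier stability theorems of this kind concern particular families. Examples are configuration spaces and their variants [CEF, Pe], the identity component of the space of commuting tuples in a Lie group [RS], reciprocal planes of braid arrangements [PY], and moduli of stable curves [To]. To our knowledge, no previous result describes the homotopy types or the homology of general symmetric varieties.

The proof of Theorem 3.8 replaces $X$ by a finite-dimensional family of very simple symmetric sets. The principle that all but boundedly many points of a tuple behave alike underlies [NS, DEF, KR]. What we need in addition is that the space of parameters describing a given tuple be contractible. We achieve this with ellipsoids, in the spirit of Vassiliev's resolutions by order complexes of Grassmannians [Va]. The passage from the family to a finite complex is an elementary form of the description of constructible data by exit paths [Tr].

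## 2. Preliminaries from semi-algebraic geometry

All spaces carry the Euclidean topology. Semi-algebraic sets have the homotopy type of finite complexes, so weak equivalences between them are homotopy equivalences. For a tuple $x=(x_1,\dots,x_N)$ and a map $\varphi:[M]\to[N]$ we write $x_\varphi=(x_{\varphi(1)},\dots,x_{\varphi(M)})$.

**Definition 2.1.** A *symmetric family* is a sequence of semi-algebraic sets $Z_N\subset B\times F^N$, $N\ge1$, with $B$ and $F$ fixed, such that $(b,x)\in Z_N$ implies $(b,x_\varphi)\in Z_M$ for all injective $\varphi$. It *admits repetitions* if this holds for all $\varphi$.

An *equivalence* $Z\to Z'$ is a sequence of homotopy equivalences $Z_N\to Z'_N$ commuting with the maps induced by injections. It is *strong* if both families admit repetitions and it commutes with the maps induced by all $\varphi$. Two families are *(strongly) equivalent* if a chain of (strong) equivalences, in either direction, joins them.

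**Definition 2.2.** A real or complex *symmetric variety* is a symmetric family of algebraic sets $X_N\subset(\mathbb R^n)^N$ or $X_N\subset(\mathbb C^n)^N$, respectively. Here $B$ is a point.

An invariant closed subset of $\mathbb A^n_\infty$ with ideal $I$ gives a complex symmetric variety: its *truncation* $X_N$ is the zero set of $I\cap\mathbb C[x_{ij}:i\le N]$. We call this variety *irreducible* if $I$ is prime. A complex symmetric variety in $\mathbb C^n$ is also a real one in $\mathbb R^{2n}$.

By equivariant Noetherianity for chains [HS, NR2], there is a $k$ such that the ideal of $X_N$ is generated by the $\operatorname{Sym}(N)$-orbit of the ideal of $X_k$ for all $N\geq k$. Thus there are finite sets $\mathcal F_1,\dots,\mathcal F_k$, where $\mathcal F_l$ consists of polynomials in $l$ points, such that
$$X_N=\{x: f(x_\varphi)=0\text{ for all } l\le k,\ f\in\mathcal F_l\text{ and injective }\varphi:[l]\to[N]\}.\tag{1}$$
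We say that $X$ has *type* $(k,d)$ if these polynomials can be chosen of degree at most $d$ in each point.

We use the following results, which hold over every real closed field [BCR, Theorems 9.2.1 and 9.3.2].

**Theorem 2.3.**

1. *(Triangulation) A compact semi-algebraic set has a semi-algebraic triangulation compatible with any finite collection of semi-algebraic subsets.*
2. *(Hardt) Let $Z\to B$ be a continuous semi-algebraic map, and fix finitely many semi-algebraic subsets of $Z$. Then $B$ has a finite semi-algebraic partition such that over each part the map is semi-algebraically trivial, compatibly with these subsets.*

Given a map $Z\to B$, we write $Z(D)$ for the preimage of $D\subset B$ and $Z(b)$ for the fibre over $b$. The next three lemmas are of a standard nature.

**Lemma 2.4.** *Let $Z$ be compact and semi-algebraic, and let $h:Z\to[0,\infty)$ be continuous and semi-algebraic. For small $\varepsilon>0$ the inclusion of $Z(0)$ in $V_\varepsilon=h^{-1}[0,\varepsilon)$ is a homotopy equivalence.*

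*Proof.* By Hardt's theorem, $V_\varepsilon\subset V_{\varepsilon'}$ is a homotopy equivalence for all small $\varepsilon<\varepsilon'$. By triangulation and compactness, given $\varepsilon'$ we find $\varepsilon$ and $U$ with $V_\varepsilon\subset U\subset V_{\varepsilon'}$ such that $U$ deformation retracts to $Z(0)$. The inclusion $V_\varepsilon\subset U$ then has a left and a right homotopy inverse, and the claim follows. ∎

**Lemma 2.5.** *Let $B$ be locally compact and semi-algebraic, let $Z\to B$ and $Z'\to B$ be proper continuous semi-algebraic maps, and let $g:Z\to Z'$ be a continuous map over $B$. If $g$ is a homotopy equivalence on each fibre, then it is a homotopy equivalence.*

*Proof.* Let $V$ be a sufficiently small open ball in $B$ around $b$. Lemma 2.4, applied to the distance from $b$, shows that $Z(b)\subset Z(V)$ and $Z'(b)\subset Z'(V)$ are homotopy equivalences. Hence so is $g:Z(V)\to Z'(V)$. Such balls form a basis of $B$. So the sets $Z'(V)$ form an open cover of $Z'$ in which the intersection of any two members is a union of members. A map that is a weak equivalence over each member of such a cover is a weak equivalence [Mc, Theorem 6]. ∎

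In particular, taking $Z'=B$, a proper map as above with contractible fibres is a homotopy equivalence.

**Lemma 2.6.** *Let $D$ be a cone with apex $b$ over a compact polyhedron $L$. Let $Z\to D$ be proper, continuous and semi-algebraic, and trivial over each segment $(b,\ell]$ with $\ell\in L$. Then $Z(b)\subset Z$ is a homotopy equivalence.*

*Proof.* We may assume $L\ne\emptyset$. Lemma 2.4 and triviality over $(b,\ell]$ show that $Z(b)\subset Z([b,\ell])$ is a homotopy equivalence. Put $\widetilde Z=\{(\ell,z):z\in Z([b,\ell])\}$. By Lemma 2.5 over $L$, the inclusion $L\times Z(b)\subset\widetilde Z$ is a homotopy equivalence. The pair can be triangulated, so $L\times Z(b)$ is a strong deformation retract. The projection $\widetilde Z\to Z$ is a quotient map that makes identifications only within $L\times Z(b)$. Hence the deformation descends to $Z$. ∎

## 3. Finite models of symmetric varieties

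Throughout this section $X$ is a symmetric variety in $\mathbb R^n$ of type $(k,d)$, given as in (1).

### 3.1. Resolution by ellipsoids

For $y\in\mathbb R^n$ let $v(y)\in W$ be the vector of all monomials in $y$ of degree at most $d$, divided by its Euclidean norm. Each $f\in\mathcal F_l$ corresponds to an $l$-linear form on $W$, again denoted by $f$. Its value at $(v(y_1),\dots,v(y_l))$ is a positive multiple of $f(y_1,\dots,y_l)$.

**Definition 3.1.** Let $x$ be a possibly empty tuple of points of $\mathbb R^n$, and let $U\subset W$ be a linear subspace. The pair $(x,U)$ is *admissible* if every form in $\mathcal F_1\cup\dots\cup\mathcal F_k$ vanishes whenever each of its arguments is a vector of $U$ or one of the $v(x_i)$, no index $i$ being used twice.

Thus $(x,0)$ is admissible exactly when $x\in X_N$. Admissibility is preserved by shrinking $U$, by permuting or deleting entries of $x$, and by appending an entry $y$ with $v(y)\in U$. For $S\subset[N]$ put $U_S=\operatorname{span}\{v(x_i):i\notin S\}$.

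**Lemma 3.2.** *For every $x\in(\mathbb R^n)^N$ there is a set $T\subset[N]$ with $|T|\le(k-1)\dim W$ such that $(x,U+U_T)$ is admissible whenever $(x,U)$ is.*

*Proof.* For $j=1,\dots,k-1$ choose $T_j$, disjoint from the previous sets, to index a basis of the span of the $v(x_i)$ with $i\notin T_1\cup\dots\cup T_{j-1}$. Let $T$ be the union of these sets, and put $T_k=[N]\setminus T$. For each $j\le k$, the space $U_T$ lies in the span of the vectors indexed by $T_j$.

By multilinearity it suffices to test argument lists made of vectors of $U$, vectors of $U_T$, and vectors $v(x_i)$ with distinct indices. We induct on the number of arguments taken from $U_T$. Pick one of them. The other arguments use at most $k-1$ indices, so they avoid some $T_j$. Expand the chosen argument in the vectors indexed by $T_j$. This gives lists of the same kind with one argument fewer from $U_T$. ∎

Set $m=0$ if $X$ admits repetitions, and $m=(k-1)\dim W$ otherwise. Let $\mathcal A$ be the compact set of symmetric matrices $A$ on $W$ with $0\preceq A\preceq \mathrm{Id}$. For $A\in\mathcal A$ put
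$$E_A=\{y\in\mathbb R^n: v(y)v(y)^{T}\preceq A\}.$$
This is the preimage under $v$ of an ellipsoid in $\operatorname{im}A$. In particular, $y\in E_A$ implies $v(y)\in\operatorname{im}A$. For $N\ge0$ define
$$Y_N=\{(A,x)\in\mathcal A\times(\mathbb R^n)^N:\ (x,\operatorname{im}A)\text{ is admissible and at most $m$ entries of $x$ lie outside }E_A\}.$$
Admissibility can be tested on the columns of $A$, so $Y_N$ is closed and semi-algebraic. The $Y_N$ form a symmetric family. Moreover, $(A,x)\in Y_N$ if and only if the subtuple $x'$ of entries outside $E_A$ has some length $s\le m$ and $(A,x')\in Y_s$.

**Proposition 3.3.** *The projection $Y\to X$ is an equivalence. It is strong if $X$ admits repetitions.*

*Proof.* The projection is proper, so by Lemma 2.5 it suffices to show that the fibre over each $x\in X_N$ is contractible. This fibre is the union of the compact semi-algebraic sets
$$C_S=\{A\in\mathcal A: (x,\operatorname{im}A)\text{ is admissible and }x_i\in E_A\text{ for all } i\notin S\},\qquad |S|\le m.$$
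These satisfy $C_S\cap C_{S'}=C_{S\cap S'}$.

Call $S$ *good* if $(x,U_S)$ is admissible. If $A\in C_S$, then $U_S\subset\operatorname{im}A$, so $S$ is good. Conversely, if $S$ is good, then the orthogonal projector $\Pi_S$ onto $U_S$ lies in $C_S$, because the $v(x_i)$ are unit vectors. For $A\in C_S$ and $t\in[0,1]$, the matrix $(1-t)A+t\Pi_S$ has image in $\operatorname{im}A$ and dominates $v(x_i)v(x_i)^T$ for $i\notin S$. So $C_S$ is star-shaped.

By the nerve theorem [Bj, Theorem 10.6], the fibre is homotopy equivalent to the complex whose vertices are the good sets of size at most $m$ and whose faces are the collections with good intersection.

Suppose first that $X$ does not admit repetitions, and take $T$ from Lemma 3.2. It is good because $(x,0)$ is admissible. If $S$ is good, then so is $S\cap T$, since $U_{S\cap T}=U_S+U_T$. Hence the complex is a cone with apex $T$.

If $X$ admits repetitions, then $f(x_\varphi)=0$ for all $f\in\mathcal F_l$ and all maps $\varphi:[l]\to[N]$. So $\emptyset$ is good and the complex is a point. In this case $Y$ admits repetitions as well, since $m=0$. ∎

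### 3.2. Capacity families

Next we make the positions of the exceptional entries part of the parameter.

**Definition 3.4.** Let $B$ be a closed semi-algebraic subset of a Euclidean space, and let $c:B\times\mathbb R^n\to\{0,1,\dots,m,\infty\}$ have semi-algebraic level sets. Put
$$Z_N=\{(b,x)\in B\times(\mathbb R^n)^N:\ \text{each $y\in\mathbb R^n$ occurs at most $c(b,y)$ times in }x\},\qquad \Sigma=Z_1.$$
We call $Z$ a *capacity family* if every $Z_N$ is proper over $B$, and every $y$ with $0<c(b,y)<\infty$ is an isolated point of $\Sigma(b)$.

The fibres of a capacity family have the same shape as the orbit closures of closed points in [KR, Theorem 3.5]. The property we need is that $Z_N(b)$ is a union of connected components of $\Sigma(b)^N$.

**Proposition 3.5.** *There is an equivalence $Z\to Y$ from a capacity family. If $m=0$, it is strong and $c$ takes only the values $0$ and $\infty$.*

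*Proof.* Let $\eta(A,y)$ be the maximum of $0$ and the largest eigenvalue of $v(y)v(y)^T-A$. This function is continuous and semi-algebraic, has values in $[0,1]$, and vanishes exactly when $y\in E_A$. To a tuple $x$ attach the measure $\nu_A(x)=\sum_i\eta(A,x_i)\delta_{x_i}$.

A measure supported on at most $m$ points is determined by its moments of degree at most $2m$, by interpolation. We identify it with this moment vector. Let $B$ be the set of triples $(R,A,\mu)$ with $R\geq0$ and
$$0\le\mu\le\nu_A(y)\quad\text{for some }(A,y)\in Y_s\text{ with }0\le s\le m\text{ and all }|y_j|\le R.$$
These are the triples with $\mu=\sum_jt_j\eta(A,y_j)\delta_{y_j}$ and $t_j\in[0,1]$. So $B$ is semi-algebraic, and its part with $R\le R_0$ is compact for every $R_0$. Put
$$Z_N=\{(R,A,\mu,x)\in B\times(\mathbb R^n)^N:\ |x_i|\le R\text{ for all }i,\ \ \nu_A(x)\le\mu\}.$$

This has the form of Definition 3.4. The capacity of $y$ is $0$ if $|y|>R$. For $|y|\le R$ it is $\infty$ if $y\in E_A$, and $\lfloor\mu(\{y\})/\eta(A,y)\rfloor\le m$ otherwise. The points of finite positive capacity are finite in number and lie outside the closed set $E_A$, so they are isolated.

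Along a convergent sequence in $B$ the measures converge weakly. Indeed, their masses and supports are bounded, and any weak limit point has at most $m$ atoms and the prescribed moments. Inequalities between measures persist under weak limits. Hence $Z_N$ is closed, and therefore proper over $B$.

If $\nu_A(x)\le\mu\le\nu_A(y)$, then the entries of $x$ outside $E_A$ form a submultiset of $y$. So $(A,x)\in Y_N$, and we obtain a map $Z\to Y$. It has the continuous section given by $R=\max_i|x_i|$ and $\mu=\nu_A(x)$. We deform $Z_N$ onto this section by first decreasing $\mu$ linearly to $\nu_A(x)$, and then decreasing $R$ linearly to $\max_i|x_i|$. Both motions stay in $Z_N$.

If $m=0$, then $\mu=0$, and the last assertion follows. ∎

### 3.3. Symmetric polyhedra

We identify a simplicial complex with its realization and give products the product cell structure.

**Definition 3.6.** A *symmetric polyhedron* is a symmetric family of subcomplexes $P_N\subset B\times K^N$, where $B$ and $K$ are finite simplicial complexes.

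**Proposition 3.7.** *Every capacity family $Z$ is equivalent to a symmetric polyhedron of the form*
$$P_N=\bigcup_{\sigma}\sigma\times Q_{\sigma,N}.\tag{2}$$
*Here $\sigma$ runs over the closed simplices of a finite complex, and $Q_{\sigma,N}\subset Q_{\tau,N}$ for $\tau\subset\sigma$. The set $Q_{\sigma,N}$ consists of the $N$-tuples in a subcomplex $K_\sigma\subset K$ that have at most $c_\sigma(C)\in\{1,\dots,m,\infty\}$ entries in each connected component $C$ of $K_\sigma$.*

*If $c$ takes only the values $0$ and $\infty$, then $Q_{\sigma,N}=K_\sigma^N$ and the two families are strongly equivalent.*

*Proof.* Apply Hardt's theorem to $\Sigma\to B$ and the level sets of $c$. We call the resulting parts of $B$ strata. A trivialization of $\Sigma$ over a stratum, applied to each entry of a tuple, trivializes $Z_N$ there. So one stratification serves for all $N$, and none of the choices below depends on $N$.

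*Step 1: a compact base.* Apply Hardt's theorem to the norm function on $B$ and the strata. We get $r_0$ and a semi-algebraic homeomorphism $B_{\ge r_0}\cong B_{=r_0}\times[r_0,\infty)$, compatible with the norm, such that each ray lies in one stratum. For $r\ge r_0$, collapsing the rays gives a retraction $B_{\le r}\to B_{\le r_0}$.

Over each collapsed segment $Z_N$ is a product. By Lemma 2.5 over $B_{\le r_0}$, the inclusion $Z_N(B_{\le r_0})\subset Z_N(B_{\le r})$ is a homotopy equivalence. Every compact subset of $Z_N$ lies over some $B_{\le r}$, so $Z(B_{\le r_0})\subset Z$ is an equivalence. We may thus assume that $B$ is compact. We triangulate it so that each open simplex lies in a stratum.

*Step 2: dual cells.* Let $b_\sigma$ be the barycentre of a simplex $\sigma$. Let $D_\sigma$ be the union of the simplices $[b_{\sigma_0},\dots,b_{\sigma_p}]$ with $\sigma\subset\sigma_0\subset\dots\subset\sigma_p$. It is a cone with apex $b_\sigma$, and each ray of this cone, with the apex removed, lies in one open simplex of $B$. By Lemma 2.6,
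$$Z_N(b_\sigma)\subset Z_N(D_\sigma)\quad\text{is a homotopy equivalence for all }N.\tag{3}$$
Put $K_\sigma=\Sigma(D_\sigma)$, and let $K$ be a triangulation of $\Sigma$ in which all $K_\sigma$ are subcomplexes.

The case $N=1$ of (3) shows that $\Sigma(b_\sigma)^N\subset K_\sigma^N$ is a homotopy equivalence. Let $Q_{\sigma,N}$ be the union of those components of $K_\sigma^N$ that correspond to components of $Z_N(b_\sigma)$. It has the form stated in the proposition, with $c_\sigma$ read off from $c(b_\sigma,\cdot)$.

Define $\iota:Z_N\to K^N$ by $\iota(b,x)=((b,x_1),\dots,(b,x_N))$. By (3), the set $Q_{\sigma,N}$ is also the union of the components of $K_\sigma^N$ that meet $\iota(Z_N(D_\sigma))$. Moreover,
$$\iota:Z_N(D_\sigma)\to Q_{\sigma,N}\quad\text{is a homotopy equivalence},\tag{4}$$
because both sides contain $Z_N(b_\sigma)$ and both inclusions are homotopy equivalences. For $\tau\subset\sigma$ we have $D_\sigma\subset D_\tau$, and hence $Q_{\sigma,N}\subset Q_{\tau,N}$. Formula (2) now defines a symmetric polyhedron.

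*Step 3: comparison.* Put $Z'_N=\bigcup_\sigma\sigma\times Z_N(D_\sigma)\subset B\times Z_N$. We claim that both maps
$$Z\longleftarrow Z'\xrightarrow{\ \mathrm{id}\times\iota\ }P$$
are equivalences. Consider a point of $Z_N$ lying over the relative interior of $[b_{\sigma_0},\dots,b_{\sigma_p}]$. It belongs to $Z_N(D_\sigma)$ exactly when $\sigma\subset\sigma_0$. So the fibre of the first map over this point is the simplex $\sigma_0$. The second map is a map over the first factor $B$, and over an interior point of $\sigma$ it is the map (4). In both cases Lemma 2.5 applies.

If $c$ takes only the values $0$ and $\infty$, then $Z_N(b)=\Sigma(b)^N$. All families above then admit repetitions, and all maps commute with them. ∎

We also need a standard retraction. On the hyperplane $\{z\in\mathbb C^a:\sum_j z_j=1\}$ put
$$\rho_t(z)=(1-t)z+t\,\frac{(|z_1|,\dots,|z_a|)}{|z_1|+\dots+|z_a|},\qquad 0\le t\le1.\tag{5}$$
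This deforms the hyperplane onto the standard simplex, which it fixes. It never enlarges the support of $z$.

**Theorem 3.8.**

1. *Every real or complex symmetric variety is equivalent to a symmetric polyhedron. If it admits repetitions, then it is strongly equivalent to one of the form $P_N=\bigcup_\sigma\sigma\times K_\sigma^N$.*
2. *Every symmetric polyhedron is equivalent to a complex symmetric variety whose members are finite unions of affine subspaces.*

*Proof.* Part (1) follows from Propositions 3.3, 3.5 and 3.7.

For (2), realize $B$ and $K$ as subcomplexes of standard simplices. Replace every cell of $P_N$ by its complex affine span. The resulting unions form a symmetric family. The homotopy (5), applied in each factor, deforms them onto the $P_N$. The embedding $(b,x)\mapsto((b,x_1),\dots,(b,x_N))$ turns this family into a symmetric variety. ∎

**Corollary 3.9.** *For fixed $n,k,d$, the symmetric varieties in $\mathbb R^n$ of type $(k,d)$ fall into finitely many equivalence classes.*

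*Proof.* We may assume $|\mathcal F_l|\le(\dim W)^l$. For each of the two possible values of $m$, the base and the capacity function of Proposition 3.5 are then defined by fixed first-order formulas. Their parameters are the coefficients of the equations. Proposition 3.7 applies Theorem 2.3 four times.

That theorem holds over all real closed fields. By the compactness theorem of logic, the complexity of its output is therefore bounded in terms of the complexity of its input. So the complexes $B$ and $K$ in (2) have boundedly many simplices. This leaves finitely many possibilities for them, for the $K_\sigma$, and for the $c_\sigma$. ∎

**Corollary 3.10.** *For every symmetric variety, $\sum_{N\geq1}\chi(X_N)\,t^N/N!$ lies in $\mathbb Q[t,e^t,e^{-t}]$. Thus for large $N$ we have $\chi(X_N)=\sum_{j\in\mathbb Z}p_j(N)j^N$, with finitely many nonzero polynomials $p_j$.*

*Proof.* Counting cells in (2) gives $\chi(X_N)=\sum_\sigma(-1)^{\dim\sigma}\chi(Q_{\sigma,N})$. Up to its constant term, the exponential generating function of $\chi(Q_{\sigma,N})$ is
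$$\prod_C\ \sum_{0\le s\le c_\sigma(C)}\frac{(\chi(C)\,t)^s}{s!}.$$
Each factor is either a polynomial or $e^{\chi(C)t}$. ∎

## 4. Homology of symmetric varieties

### 4.1. Irreducible varieties

An $\mathrm{FS}^{\mathrm{op}}$-module is a contravariant functor from nonempty finite sets and surjections to modules over a ring. The homology of a family that admits repetitions is such a module. We use the following theorem of Sam and Snowden [SS, §8.1].

**Theorem 4.1.** *Over a noetherian ring, submodules of finitely generated $\mathrm{FS}^{\mathrm{op}}$-modules are finitely generated. Over a field, the dimension of the value of a finitely generated module at $[N]$ equals $\sum_{j\geq1}p_j(N)j^N$ for large $N$, with finitely many nonzero polynomials $p_j$.*

Once a finite model is available, one can apply this theorem to chain groups, as in [BEFR].

**Theorem 4.2.** *Let $X$ be an irreducible complex symmetric variety or, more generally, a real or complex symmetric variety that admits repetitions. There is an integer $e$ such that the following hold for every $q\geq0$.*

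1. *For every noetherian commutative ring $R$, the $\mathrm{FS}^{\mathrm{op}}$-module $N\mapsto H_q(X_N;R)$ is finitely generated.*
2. *For every field $\mathbb F$ there are polynomials $p_1,\dots,p_e$ such that $\dim H_q(X_N;\mathbb F)=\sum_{j=1}^ep_j(N)j^N$ for large $N$.*
3. *One positive integer annihilates the torsion of $H_q(X_N;\mathbb Z)$ for all $N$.*

*Proof.* Let $I$ be an invariant prime ideal. By [KR, Theorem 3.12], there are a field extension $L/\mathbb C$ and a prime ideal $\mathfrak p$ in $n$ variables over $L$ such that $I$ is the contraction of the ideal generated by all $f(x_{i1},\dots,x_{in})$ with $f\in\mathfrak p$ and $i\in\mathbb N$. That ideal is stable under every substitution $x_{ij}\mapsto x_{\varphi(i)j}$, and hence so is $I$. So irreducible varieties admit repetitions.

By Theorem 3.8 we may replace $X$ by $P_N=\bigcup_\sigma\sigma\times K_\sigma^N$. Order the vertices and regard $B$ and $K$ as simplicial sets, with finite sets of $q$-simplices $B_q$ and $K_q$. Then $P_N$ is the realization of a simplicial subset of $B\times K^N$, naturally for all maps of index sets. Therefore $H_q(P_N;R)$ is a subquotient of the $\mathrm{FS}^{\mathrm{op}}$-module
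$$N\longmapsto R[B_q\times (K_q)^N].$$
This module is generated by the finitely many basis elements whose word in $K_q$ has no repeated letter. Theorem 4.1 gives (1).

It also gives (2), with $e$ the number of vertices of $K$, because $B\times K^N$ has $O(N^qe^N)$ cells of dimension $q$. The torsion subgroups form a submodule. This submodule is finitely generated, which gives (3). ∎

**Example 4.3.** Exponential growth occurs even for smooth irreducible varieties. Consider the tuples of points $(b_i,x_i,y_i)\in\mathbb C^3$ for which all $b_i$ equal a common value $b$ and $x_i(x_i-1)=by_i$. The fibre over $b=0$ has $2^N$ components, indexed by $w\in\{0,1\}^N$. Removing all but one of them leaves a copy of $\mathbb C^{N+1}$, with coordinates $b$ and $(x_i-w_i)/b$. Any two of these charts meet in $\{b\neq0\}\simeq S^1$. So $X_N$ is homotopy equivalent to a wedge of $2^N-1$ two-spheres.

**Example 4.4.** Let $\Gamma$ be a real or complex linear algebraic group, for instance a compact Lie group. Theorem 4.2 applies to the spaces $\operatorname{Hom}(\mathbb Z^N,\Gamma)$ of commuting tuples. It also applies to the tuples generating a nilpotent group of given class bound, or a solvable group of given derived length bound. For reductive $\Gamma$, Ramras and Stafa [RS] proved rational representation stability, with an explicit range, for the identity component of $\operatorname{Hom}(\mathbb Z^N,\Gamma)$. Our result gives no explicit range, but it covers all components and integer coefficients.

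### 4.2. Reducible varieties

We now show that a single exceptional point is enough to destroy stability. Consider the following finite data:

- a set $J$, and a nonempty alphabet $\Lambda_j$ for each $j\in J$;
- a set $L$, and for each $\ell\in L$ an alphabet $\Lambda_\ell$ that may contain a special letter $*$ and contains at least one other letter;
- for each $\ell\in L$, a nonempty list of triples $(\epsilon_\nu,j_\nu,g_\nu)$ with $\epsilon_\nu=\pm1$, $j_\nu\in J$ and $g_\nu:\Lambda_\ell\to\Lambda_{j_\nu}$.

Let $M_N$ be the abelian group with generators $[j,w]$, for $j\in J$ and $w\in\Lambda_j^N$, and relations
$$\sum_\nu\epsilon_\nu\,[j_\nu,g_\nu(u)]=0\qquad(\ell\in L,\ u\in\Lambda_\ell^N\text{ containing $*$ at most once}).\tag{6}$$
The maps $g_\nu$ are applied letter by letter.

**Lemma 4.5.** *From such data one can compute an invariant closed subset of some $\mathbb A^n_\infty$, defined by linear equations and quadratic monomials, whose truncations are connected and satisfy $H_1(X_N;\mathbb Z)\cong M_N$.*

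*Proof.* We build two 2-complexes, each with one vertex.

- The complex $B$ has a loop for each $j\in J$. For each $\ell\in L$ it has a polygon attached along $\prod_\nu j_\nu^{\epsilon_\nu}$.
- The complex $\Sigma$ has a loop $(j,a)$ for each $a\in\Lambda_j$. For each $a\in\Lambda_\ell$ it has a polygon $(\ell,a)$ attached along $\prod_\nu(j_\nu,g_\nu(a))^{\epsilon_\nu}$.

Forgetting letters gives a map $\theta:\Sigma\to B$ that is a homeomorphism on each open cell. Let $\Sigma'$ be the subcomplex of $\Sigma$ obtained by removing the open polygons $(\ell,*)$. Put
$$P_N=\{x\in\Sigma^N:\ \theta(x_1)=\dots=\theta(x_N),\text{ and at most one }x_i\text{ lies outside }\Sigma'\}.$$
This is a 2-complex with one vertex. Its loops are the generators $[j,w]$, and its 2-cells are the relations (6). So it is connected, and $H_1(P_N;\mathbb Z)=M_N$.

Subdivide $B$ and $\Sigma$ barycentrically twice. Then $\Sigma$ is a flag simplicial complex, $\Sigma'$ is a full subcomplex, and $\theta$ is simplicial and injective on each simplex. Let $n$ be the number of vertices of $\Sigma$, realize $\Sigma$ in the standard simplex of $\mathbb C^n$, and extend $\theta$ linearly. Define $X_N\subset(\mathbb C^n)^N$ by the following equations, for all $i\ne i'$:

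- $\sum_az_{ia}=1$ and $\theta(z_i)=\theta(z_{i'})$;
- $z_{ia}z_{ia'}=0$ for distinct non-adjacent vertices $a,a'$;
- $z_{ia}z_{i'a'}=0$ for vertices $a,a'$ outside $\Sigma'$.

The nonnegative real points of $X_N$ form $P_N$. Each $z_i$ is supported on a simplex, on which $\theta$ is injective, so $\theta(\rho_t(z_i))=\rho_t(\theta(z_i))$. Hence the homotopy (5) preserves $X_N$ and deforms it onto $P_N$.

Every simplex of $B$ lifts to $\Sigma'$, so the projections $X_{N+1}\to X_N$ are surjective. Thus the $X_N$ are the truncations of the closed subset of $\mathbb A^n_\infty$ given by the same equations. ∎

**Theorem 4.6.** *From a nonzero polynomial $p\in\mathbb Z[t_1,\dots,t_r]$ one can compute an invariant closed subset of some $\mathbb A^n_\infty$, defined by linear equations and quadratic monomials, whose truncations are connected and satisfy*
$$H_1(X_N;\mathbb Z)\cong\bigoplus_{w\in\{0,\dots,r\}^N}\mathbb Z/p(|w|_1,\dots,|w|_r)\qquad\text{for all }N\geq1.$$

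*Proof.* Let $\Lambda=\{0,\dots,r\}$. For $w\in\Lambda^N$ let $w^{(i)}$ be the word obtained by replacing the $i$-th letter by $0$. For $a\in[r]$ define an endomorphism of $\mathbb Z[\Lambda^N]=\mathbb Z[\Lambda]^{\otimes N}$ by
$$h_a(w)=\sum_{i:\,w_i=a}\bigl(w-w^{(i)}\bigr).$$
Let $e_0,\dots,e_r$ be the standard basis of $\mathbb Z[\Lambda]$. Then $h_a$ is the sum, over the $N$ tensor factors, of the map that sends $e_a$ to $e_a-e_0$ and kills the other basis vectors.

In the basis $z_0=e_0$ and $z_b=e_b-e_0$ for $b\geq1$, that map is the projection onto $\mathbb Zz_a$. So $h_a$ multiplies $z_{w_1}\otimes\dots\otimes z_{w_N}$ by $|w|_a$. The group in the theorem is therefore the cokernel of $p(h_1,\dots,h_r)$. By Lemma 4.5 it suffices to present this cokernel in the form (6).

Write $p=\sum p_\alpha t^\alpha$, where $\alpha$ runs over all exponent vectors with $|\alpha|\le\deg p$. For each $\alpha$ take generators $F_\alpha(w)$ with $w\in\Lambda^N$, and extend $F_\alpha$ linearly. For each $\alpha\ne0$ choose $a$ with $\alpha_a>0$, and let $\beta$ be obtained from $\alpha$ by lowering $\alpha_a$ by one. Take further generators $G_\alpha(u)$ with $u\in(\Lambda\cup\{\bullet\})^N$.

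Let $\bar u$ denote $u$ with every $\bullet$ replaced by $a$. Let $w^\bullet$ denote $w$ with every $a$ replaced by $\bullet$. We impose the following relations:

- **(a)** $G_\alpha(w)=0$ for $w\in\Lambda^N$.
- **(b)** $G_\alpha(u)-G_\alpha(u')=F_\beta(\bar u)-F_\beta(\bar u^{(i)})$, whenever $u_i=\bullet$ and $u'$ arises from $u$ by changing this one letter to $a$.
- **(c)** $F_\alpha(w)=G_\alpha(w^\bullet)$ for $w\in\Lambda^N$.
- **(d)** $\sum_\alpha p_\alpha F_\alpha(w)=0$ for $w\in\Lambda^N$.

Relations (a), (c) and (d) have the form (6) with alphabet $\Lambda$. For (b) use the alphabet $\Lambda\cup\{\bullet,*\}$, where $*$ marks position $i$. The four maps fix $\Lambda$ and send $(\bullet,*)$ to $(\bullet,\bullet)$, $(\bullet,a)$, $(a,a)$ and $(a,0)$, respectively. Words without $*$ give the trivial relation.

By induction on the number of letters $\bullet$, relations (a) and (b) together are equivalent to
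$$G_\alpha(u)=\sum_{i:\,u_i=\bullet}\bigl(F_\beta(\bar u)-F_\beta(\bar u^{(i)})\bigr).$$
So they serve exactly to eliminate the generators $G_\alpha$. Relation (c) then reads $F_\alpha=F_\beta\circ h_a$. This eliminates $F_\alpha$ for $\alpha\ne0$ and gives $F_\alpha=F_0\circ h_1^{\alpha_1}\cdots h_r^{\alpha_r}$. What remains are the generators $F_0(w)$ and the relations $F_0(p(h_1,\dots,h_r)w)=0$. ∎

**Example 4.7.** For $p=t_1-t_2$, the first Betti numbers are the central trinomial coefficients $1,3,7,19,51,\dots$. They grow like $3^N/\sqrt N$, so they satisfy no linear recurrence with constant coefficients. For $p=t_1+1$, the group $H_1(X_N;\mathbb Z)$ is finite and contains an element of order $N+1$. Thus parts (2) and (3) of Theorem 4.2 both fail for reducible varieties.

**Corollary 4.8.** *Given finitely many rational equations for an invariant closed subset of $\mathbb A^n_\infty$, with $n$ part of the input, each of the following properties is undecidable:*

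1. *$H_1(X_N;\mathbb Q)=0$ for all $N$.*
2. *The FI-module $N\mapsto H^1(X_N;\mathbb Q)$ is finitely generated.*
3. *The first Betti numbers $b_1(X_N)$ eventually satisfy a linear recurrence with constant coefficients.*

*Proof.* We have (1) ⇒ (2) ⇒ (3), since a finitely generated FI-module has eventually polynomial dimension [CEF]. Given $g\in\mathbb Z[t_1,\dots,t_r]$, apply Theorem 4.6 to
$$p=g^2+(t_1+\dots+t_{r+2}-t_{r+1}^2)^2.$$
Then $b_1(X_N)=\sum_s\binom Ns u_s$. Here $u_s$ is the sum of the multinomial coefficients $s!/(a_1!\cdots a_{r+2}!)$ over the zeros $a\in\mathbb Z_{\ge0}^{r+2}$ of $p$ with $\sum a_j=s$.

If $g$ has no zero in $\mathbb Z_{\geq0}^r$, then (1) holds. Otherwise $u_s$ vanishes when $s$ is not a square and is positive for all large squares. A rational power series with arbitrarily long runs of zero coefficients is a polynomial. So $U(t)=\sum u_st^s$ is not rational. Neither is $(1-t)^{-1}U(t/(1-t))$, which up to its constant term is the generating function of $b_1(X_N)$. Thus (3) fails.

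Each of the three properties therefore decides whether $g$ has a zero in $\mathbb Z_{\geq0}^r$. By the negative solution of Hilbert's tenth problem [Ma], no algorithm does this. ∎

## 5. Equivariant semi-algebraic sets

Inequalities that involve one point at a time can be added to Theorem 3.8.

**Corollary 5.1.** *Let $X$ be a symmetric variety in $\mathbb R^n$, and let $F\subset\mathbb R^n$ be locally closed and semi-algebraic. Then the family $X_N\cap F^N$ is equivalent to a symmetric polyhedron.*

*Proof.* If $F$ is not closed, add the coordinate $1/\operatorname{dist}(y,\overline F\setminus F)$. So we may assume that $F$ is closed. Restrict the families $Y$ and $Z$ of Section 3 to tuples in $F$, which amounts to setting $c=0$ outside $F$. The fibres in Proposition 3.3 are unchanged, and the deformation in Proposition 3.5 does not move $x$. Now apply Proposition 3.7. ∎

Projections of equivariant semi-algebraic sets need not be defined by finitely many orbits of conditions. For instance, consider the tuples of closed half-planes that contain a common point of the unit circle. As in [KR, Example 4.5], regular polygons just inside the circle show that membership cannot be tested on subtuples of bounded length. Finite generation of homology nevertheless holds for projections of this kind. The proof uses fibred joins, as in [BZ].

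**Theorem 5.2.** *Let $B$ be compact and semi-algebraic, let $\Sigma\subset B\times\mathbb R^n$ be closed and semi-algebraic, and put $X_N=\bigcup_{b\in B}\Sigma(b)^N$. For every $q$ and every noetherian commutative ring $R$, the $\mathrm{FS}^{\mathrm{op}}$-module $N\mapsto H_q(X_N;R)$ is finitely generated.*

*Proof.* Let $B'$ be the join of $q+2$ copies of $B$, which is compact and semi-algebraic. For $b'=\sum t_jb_j\in B'$ put $\Sigma'(b')=\bigcap_{t_j>0}\Sigma(b_j)$. The set $\Sigma'$ is closed and semi-algebraic. Let $J_N=\{(b',x):x\in\Sigma'(b')^N\}$.

The projection $J_N\to X_N$ is proper and surjective. Its fibre over $x$ is the join of $q+2$ copies of the nonempty compact semi-algebraic set $\{b:x\in\Sigma(b)^N\}$, so it is $q$-connected. By Smale's theorem [Sm], a proper surjection of locally compact polyhedra with $q$-connected, locally contractible fibres is bijective on $\pi_i$ for $i\le q$ and surjective on $\pi_{q+1}$. Hence $H_q(J_N;R)\cong H_q(X_N;R)$ as $\mathrm{FS}^{\mathrm{op}}$-modules.

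Adding a parameter $r\geq\max_i|x_i|$ gives a capacity family over $B'\times[0,\infty)$, with capacities $0$ and $\infty$, that is strongly equivalent to $J$. Proposition 3.7 and the proof of Theorem 4.2 finish the argument. ∎

**Remark 5.3.** Corollary 5.1 does not extend to inequalities between different points. For $n=1$, the conditions $(x_i-x_j)^2>0$ define a set with $N!$ connected components, whereas $B\times K^N$ has only exponentially many cells.
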